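\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mat}[4]{\begin{pmatrix} #1 & #2 \\ #3 & #4 \end{pmatrix}}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Lemma}[Proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Proposition]{Remark}

\begin{document}
\title[An optimal Frey--Mazur theorem]
{An optimal Frey--Mazur theorem \\ in odd characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Frey--Mazur conjecture over function fields of odd
characteristic $p$, with the best possible exponent of the degree of
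the field. If two non-isotrivial elliptic curves over a degree $d$
extension of $k(t)$ are $N$-congruent, where $p \nmid N$ and
$N > c(p)\,d^{1/3}$, then they are geometrically isogenous.
\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $N \ge 3$ and a field $K$ in which $N$ is invertible.
We call elliptic curves $E_1$ and $E_2$ over $K$ {\em $N$-congruent}
when there is a Galois equivariant isomorphism $E_1[N] \to E_2[N]$.
Any isogeny of degree prime to $N$ gives one. The Frey--Mazur
conjecture, which grew out of a question in \cite{Mazur}, predicts
that over a number field $N$-congruent curves are isogenous once $N$
is large. In its strong form the bound on $N$ depends only on the
degree of the field; see \cite{BT}, \cite{Darmon}.

Congruent pairs are parametrised by the surfaces
\[ Z(N,\eps) = (X_1 \times X_2)/G, \qquad G = \SL_2(\Z/N\Z)/\{\pm 1\}. \]
Here $X_1$ and $X_2$ are the modular curves of full level $N$ with
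Weil pairings $\zeta$ and $\zeta^\eps$, and $G$ acts diagonally. The
place of these surfaces in the Enriques classification was found by
Kani and Schanz \cite{KS}. Fisher \cite{Fisher} gave equations for
the elliptic ones, and these supply infinitely many non-isogenous
congruent pairs over $\Q(t)$ for each $N \le 12$. For large $N$ one
expects the opposite, namely that only the obvious curves on
$Z(N,\eps)$ have small gonality.

This is the function field form of the conjecture. Bakker and
Tsimerman \cite{BT} proved it in characteristic $0$ for prime $N$,
using hyperbolic geometry. Their theorem bounds $N$ by an unspecified
function of the gonality. In positive characteristic Sajadi
\cite{Sajadi} has recently treated semistable curves, with a bound
depending on the genus and the characteristic. We find the true order
of growth in the gonality, with no condition on the reduction.

\begin{Theorem}
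\label{thm1}
Let $k$ be a field of odd characteristic $p$, and let $K$ be an
extension of $k(t)$ of degree $d$. Let $E_1$ and $E_2$ be elliptic
curves over $K$ whose $j$-invariants are transcendental over $k$.
Suppose that they are $N$-congruent, where $p \nmid N$.
\begin{enumerate}
\item[(i)] If $E_1$ and $E_2$ are not isogenous over $\overline{K}$
then $N \le c(p)\, d^{1/3}$.
\item[(ii)] If $E_1$ and $E_2$ are not isogenous over $K$ then
$N \le c(p,\theta)\, d^{1/2 + \theta}$ for every $\theta > 0$. If in
addition $N$ is prime then $N \le c(p)\, d^{1/2}$.
\end{enumerate}
\end{Theorem}

\begin{Remark}
Neither exponent can be lowered. Let $k$ be algebraically closed.
Curves over $k(t)$ with $j$-invariants $t$ and $1/t$ are not
geometrically isogenous, since these functions have different poles.
They become $N$-congruent over an extension of degree at most
$|\SL_2(\Z/N\Z)| < N^3$. For (ii) let $N$ be prime, let $j(E) = t$,
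and let $K$ be the field of definition of an unordered pair of lines
in $E[N]$. Then $d = N(N+1)/2$, and $E$ is $N$-congruent over $K$ to
its twist by the quadratic character permuting the two lines.
\end{Remark}

Theorem~\ref{thm1} is a consequence of the following statement about
$Z(N,\eps)$. It may be compared with the bound of Abramovich \cite{Ab}
for the gonality of $X(N)$, which also has order $N^3$.

\begin{Theorem}
\label{thm2}
Let $k$ be algebraically closed of odd characteristic $p \nmid N$. Let
$B$ be the normalisation of an irreducible curve on $Z(N,\eps)$ over
$k$. Suppose that both $j$-invariants are non-constant on $B$, and
that the elliptic curves at its generic point are not geometrically
isogenous. Then $B$ has gonality at least $N^3/c(p)$.
\end{Theorem}

The constants are effectively computable. They are not uniform in
$p$, and we do not obtain the corresponding theorems in characteristic
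$0$ or $2$.

The idea behind Theorem~\ref{thm2} is this. The fibres of a map
$B \to \PP^1$ of small degree give a moving finite subset of
$X_1 \times X_2$ whose points often collide. An interpolation argument
bounds the number of collisions, but misses a contradiction by a
factor of $2$. We therefore add in the images of these points under
powers of Frobenius, applied separately in the two coordinates. The
new points collide over the supersingular locus, and with suitable
multiplicities this gains any factor less than $2(1 + 1/p)$.

Several of the tools are borrowed. The use of rational supersingular
points to bound gonality goes back to Ogg; see Poonen \cite{Poonen}.
The quadratic form in Lemma~\ref{lem:Q} is the one behind the
Drinfeld--Vl\u{a}du\c{t} bound \cite{DV}, which modular curves attain
\cite{Ihara}, and which Hallouin and Perret \cite{HP} derived from the
Hodge index theorem. The degree count in Section~\ref{sec:interp} is a
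simple slope inequality in the sense of Bost \cite{Bost}.
Section~\ref{sec:isog} draws on Mochizuki's deformation theory of
indigenous bundles \cite{Moch}.

In Section~\ref{sec:mod} we deduce Theorem~\ref{thm1} from
Theorem~\ref{thm2}. In Section~\ref{sec:interp} we reduce
Theorem~\ref{thm2} to a lower bound for the degree of a curve on
$X_1 \times X_2$. That bound is proved in Sections~\ref{sec:small}
and~\ref{sec:isog}.

\section{Modular curves over $\F_{p^2}$}
\label{sec:mod}

Unless we say otherwise, $k$ is algebraically closed of odd
characteristic $p \nmid N$, and implied constants depend only on $p$.
We put $q = p^2$ and $m = |G|$, so that $N^3/4 \le m \le N^3/2$. We
use the following standard facts; see \cite{KM} and
\cite[Section~3]{Poonen}.

The map $j : X_i \to \PP^1$ is the quotient by $G$. The genus $g$ of
$X_i$, its divisor of cusps $\infty_i$, and its reduced divisor of
supersingular points $S_i$ satisfy
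\[ 2g - 2 = \frac{m}{6} - \frac{m}{N}, \qquad \deg \infty_i = \frac{m}{N},
\qquad \deg S_i = s := \frac{(p-1)m}{12}. \]
The universal elliptic curve is semistable, its Hasse invariant has
divisor $S_i$, and its Kodaira--Spencer map is an isomorphism
$\omega^{2} \to \Omega^1(\infty_i)$. Letting Frobenius act on the
level structure as the scalar $-p$ gives a model over $\F_q$ for
$X_i$, for the action of $G$, and for the universal curve. In this
model every supersingular point is rational, and the elliptic curve
above it has Frobenius endomorphism $-p$. We write
$\phi : X_i \to X_i$ for the $q$-power Frobenius morphism of this
model.

We also recall that if one curve dominates another then the gonality
of the second is at most that of the first
\cite[Proposition~A.1]{Poonen}.

\begin{Lemma}
\label{lem:gon}
Let $Y$ be a smooth projective geometrically connected curve over
$\F_q$. Every non-constant $f \in k(Y)$ has
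$(q+1) \deg f \ge |Y(\F_q)|$.
\end{Lemma}
\begin{proof}
Let $\phi$ be the Frobenius morphism of $Y$. The maps $f$ and
$f \circ \phi$ have different degrees. So the diagonal in
$\PP^1 \times \PP^1$ pulls back under $(f, f \circ \phi)$ to an
effective divisor of degree $(q+1)\deg f$. This divisor contains
$Y(\F_q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}, assuming Theorem~\ref{thm2}]
Let $K'$ be a compositum of $K$ and $\overline{k}$. It is the function
field of a curve $B'$ over $\overline{k}$ of gonality at most $d$. The
congruence defines a map $B' \to Z(N,\eps)$ for some $\eps$. Applying
Theorem~\ref{thm2} to its image proves (i).

For (ii) we may assume that $N \ge 5$, and by (i) that the curves are
geometrically isogenous. Then $\Hom_{\overline{K}}(E_1,E_2) \cong \Z$,
and the Galois group of $K$ acts on it by a non-trivial quadratic
character $\chi$. Put $N' = N/\gcd(N,2)$ and let $\rho$ be the
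representation on $E_1[N']$. Comparing traces on $E_1[N]$ and $E_2[N]$
shows that $\rho(\gamma)$ has trace zero whenever $\chi(\gamma) = -1$.
Fix such a $\gamma$, and let ${\mathcal A} \subset M_2(\Z/N'\Z)$ be
the ring spanned by $\rho(\ker \chi)$. Then ${\mathcal A}$ and
$\rho(\gamma){\mathcal A}$ are orthogonal for the trace pairing, which
is perfect. Hence $|{\mathcal A}| \le N^2$.

Let $H \subset \SL_2(\Z/N'\Z)$ be the image of the Galois group of
$K'$. The ring ${\mathcal A}$ contains a subgroup of $H$ of index at
most $2$, together with all its scalar multiples. So $|H|$ is at most
$2N^2$ divided by the number of squares in $(\Z/N'\Z)^\times$. Thus
$|H| \le N^{1+o(1)}$, and $|H| \ll N$ if $N$ is prime. The curve $B'$
dominates $X(N')/H$, which has $\gg N^3/|H|$ supersingular points, all
rational over $\F_q$. Lemma~\ref{lem:gon} gives $d \gg N^3/|H|$.
\end{proof}

By a {\em correspondence} we mean an irreducible curve
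$D \subset X_1 \times X_2$ that is not a fibre of either projection.
Let $C$ be its normalisation, with projections $x : C \to X_1$ and
$y : C \to X_2$. We put $\deg D = \deg x + \deg y$. We say that $D$ is
{\em separable} if $x$ and $y$ are separable, and {\em special} if the
two elliptic curves over $k(C)$ are geometrically isogenous. In the
latter case they are isogenous at every point of $D$ away from the
cusps.

\begin{Remark}
\label{rem:sep}
If $x$ is inseparable then it factors through the $p$-power Frobenius
$X_1' \to X_1$, where $X_1'$ is another component of the modular curve
of level $N$. Replacing $X_1$ by $X_1'$ lowers the degree, respects
the action of $G$, does not change $C$, and alters the first elliptic
curve only by an isogeny. The same applies to $y$. After finitely many
such steps the correspondence is separable.
\end{Remark}

\begin{Proposition}
\label{prop:deg}
There is a constant $\eta = \eta(p) > 0$ such that every
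correspondence of degree at most $\eta m$ is special.
\end{Proposition}

The next lemma is needed both to prove Proposition~\ref{prop:deg} and
to apply it. For a finitely supported real sequence
$w = (w_a)_{a \in \Z}$ we put
\[ Q(w) = \sum_a w_a^2 - (p-1) \sum_{a<b} p^{a-b} w_a w_b. \]

\begin{Lemma}
\label{lem:Q}
Let $w_a = \max(0, 1 - |a|/n)$, and let $w^+$ be obtained from $w$ by
setting the terms with $a < 0$ equal to zero. As $n \to \infty$ we
have $Q(w) \to 0$ and $Q(w^+) \to p/(2p-2)$.
\end{Lemma}
\begin{proof}
For any finitely supported sequence,
\[ Q(w) = \frac{p-1}{2} \sum_{j \ge 1} p^{-j} \sum_a (w_{a+j} - w_a)^2. \]
By Cauchy--Schwarz the inner sum is at most $j^2$ times its value at
$j=1$. That value is $2/n$ for $w$, and $1 + 1/n$ for $w^+$. For $w^+$
the inner sum tends to $j$, and $\sum j p^{-j} = p/(p-1)^2$.
\end{proof}

\section{Proof via interpolation}
\label{sec:interp}

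We prove Theorem~\ref{thm2}, assuming Proposition~\ref{prop:deg}.

For $0 \le a < n$ let $w_a = 1 - a/n$ and $\gamma_a = p^{-a} w_a$. In
this section the indices $a$ and $b$ always run over this range. Put
\[ \gamma = \sum_a \gamma_a, \qquad
\tau = \sum_{a,b} w_{\min(a,b)}^2 \, \gamma_{\max(a,b)}. \]
As $n \to \infty$ we have, using Lemma~\ref{lem:Q},
\[ \tau \to \sum_{j \ge 0} (2j+1)p^{-j} = \frac{p(p+1)}{(p-1)^2},
\qquad 2 \gamma \, Q(w^+) \to \frac{p^2}{(p-1)^2}. \]
We may therefore fix $n$, depending only on $p$, so that
\begin{equation}
\label{gap}
\tau > 2 \gamma \, Q(w^+).
\end{equation}

Let $d$ be the gonality of $B$. We may assume $d \le m$. Let $C$ be
the normalisation of the inverse image of our curve in
$X_1 \times X_2$. It may be disconnected, and $C/G = B$. By
Remark~\ref{rem:sep} we may assume that its projections $x$ and $y$
are separable. We put $e = \deg x + \deg y$.

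A map $B \to \PP^1$ of least degree is separable. So we have a
separable map $C \to \PP^1$ of degree $dm$. Let $T \to \PP^1$ be a
connected Galois cover splitting it, say of degree $r$, and let
$P_1, \ldots, P_{dm}$ be the distinct morphisms $T \to C$ over
$\PP^1$. For any divisor $Z$ on $C$ we have
$\sum_i \deg P_i^* Z = r \deg Z$. If $\Delta_C$ is the diagonal in
$C \times C$, then $\sum_{j \ne i} (P_i,P_j)^* \Delta_C$ is the
pullback by $P_i$ of the different of $C \to \PP^1$. This different
has degree at least $\deg K_C$. The Hurwitz formula for $x$ and $y$
now gives
\begin{equation}
\label{collisions}
\sum_{i<j} \deg (P_i,P_j)^* \Delta_C \ge \frac{r}{2} (g-1) e
= \frac{rme}{24} \Big( 1 - \frac{6}{N} \Big).
\end{equation}

Let $k'$ be an algebraic closure of $k(T)$, and let
$\Pi \subset (X_1 \times X_2)(k')$ be the set of points
$(\phi^a x P_i, \phi^b y P_i)$. These $n^2 dm$ points are distinct,
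since the inseparable degrees of the coordinates determine $a$ and
$b$, and $(x,y)$ is birational onto its image.

\begin{Lemma}
\label{lem:interp}
There is an integer $\lambda \ll \sqrt{dm}$ with the following
property. Let $L$ be the exterior product of line bundles of degree
$\lambda$ on $X_1$ and $X_2$. For all large $\nu$ the map
\[ H^0(L^{\nu}) \otimes_k k' \longrightarrow
\bigoplus_{P \in \Pi} L^{\nu} \otimes \OO_P/{\mathfrak m}_P^{\nu} \]
is surjective.
\end{Lemma}
\begin{proof}
Blow up $\Pi$. By Serre vanishing it is enough that $L$ minus the sum
of the exceptional curves be ample. We use Nakai's criterion. The
self-intersection is $2\lambda^2 - n^2 dm$. Let $\Gamma$ be an
irreducible curve over $k'$ that meets $\Pi$, with multiplicities
$\mu_P$. We need $\sum \mu_P < L \cdot \Gamma$.

The set $\Pi$ consists of $n^2 d$ orbits of $G$, and the coordinates
of its points have trivial stabiliser. So if $\Gamma$ is a fibre then
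$\sum \mu_P \le n^2 d$, whereas $L \cdot \Gamma = \lambda$.

Otherwise $\Gamma$ is a correspondence. It is not special, because the
elliptic curves at a point of $\Pi$ are not isogenous.
Proposition~\ref{prop:deg} over $k'$ gives $m \ll \deg \Gamma$. By
adjunction and the Hodge index theorem,
\[ \sum \mu_P(\mu_P - 1) \le \Gamma^2 + (2g-2) \deg \Gamma + 2
\ll (\deg \Gamma)^2. \]
Cauchy--Schwarz then gives
$\sum \mu_P \ll |\Pi| + |\Pi|^{1/2} \deg \Gamma \ll \sqrt{dm}\, \deg \Gamma$,
whereas $L \cdot \Gamma = \lambda \deg \Gamma$. A large enough
multiple of $\sqrt{dm}$ meets all three conditions.
\end{proof}

Let $\xi = (\xi_1,\xi_2) : V \to X_1 \times X_2$ be a morphism from a
smooth variety. On $X_1 \times X_2 \times V$ let $I_a$ be the ideal of
the divisor where the first coordinate equals $\phi^a \xi_1$, and
$J_b$ that of the divisor where the second equals $\phi^b \xi_2$. Let
$Y_{ab}(\xi)$ be the subscheme defined by the sum of the ideals
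\[ I_a^\alpha J_b^\beta \qquad \text{with} \qquad
\alpha/\gamma_a + \beta/\gamma_b \ge \nu. \]
It is finite and flat over $V$. Given finitely many morphisms $\xi$
from $V$, we define their {\em defect} to be the direct image on $V$
of the cokernel of $\OO \to \bigoplus_{\xi,a,b} \OO_{Y_{ab}(\xi)}$.
This coherent sheaf commutes with base change, and surjects onto the
defect of any subcollection.

\begin{Lemma}
\label{lem:defect}
\begin{enumerate}
\item[(i)] At each generic point of $S_1 \times X_2$ or
$X_1 \times S_2$, the defect of the identity map of $X_1 \times X_2$
has length
\[ \ell_1 = \tfrac13 \gamma \nu^3 \sum_{a<b} p^{a-b} w_a w_b + O(\nu^2). \]
\item[(ii)] At each generic point of $\Delta_C$, the defect of the two
maps $C \times C \to C \to X_1 \times X_2$ has length
$\ell_2 = \tfrac13 \tau \nu^3 + O(\nu^2)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $R$ be a discrete valuation ring and $z_a \in R$ distinct
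elements. By the confluent Vandermonde determinant, the cokernel of
$R[u] \to \bigoplus_a R[u]/(u - z_a)^{l_a}$ has length
\begin{equation}
\label{vdm}
\sum_{a<a'} l_a l_{a'} \ord(z_a - z_{a'}).
\end{equation}
We apply this with $R$ the completed local ring at the point in
question.

(i) By symmetry we consider $S_1 \times X_2$. Subschemes with
different $b$ are disjoint over $R$, so we fix $b$. Let $u$ be a local
parameter over $\F_q$ at the supersingular point, and $v$ a generator
of $J_b$. Then $I_a = (u - z^{q^a})$ where $z$ is a uniformiser of
$R$. The cokernel is graded by the powers of $v$. In degree
$\beta < \gamma_b \nu$ it has length~\eqref{vdm} with
$l_a = \lceil \gamma_a(\nu - \beta/\gamma_b) \rceil$ and
$\ord(z_a - z_{a'}) = q^a$. Summing over $\beta$ gives
\[ \tfrac13 \gamma_b \nu^3 \sum_{a<a'} q^a \gamma_a \gamma_{a'} + O(\nu^2). \]
We have $q^a \gamma_a \gamma_{a'} = p^{a-a'} w_a w_{a'}$, and it
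remains to sum over $b$.

(ii) Subschemes with different $(a,b)$ are disjoint over $R$. By
symmetry we may assume $a \le b$. The two $j$-invariants are \'etale
coordinates near the points concerned. After translating them, one
subscheme is defined by monomials in $u$ and $v$, and the other by the
same monomials in $u - z_1$ and $v - z_2$. Since $x$ and $y$ are
separable, $\ord z_1 = q^a$ and $\ord z_2 = q^b$. Put $h = q^{b-a}$
and $c = z_2/z_1^{h} \in R^\times$. As $h$ is a power of $p$,
\[ v' := v - c u^{h} = (v - z_2) - c(u - z_1)^{h}. \]
We have $w_a \le 2^{b-a} w_b$, and so $h/\gamma_a \ge 1/\gamma_b$.
Hence neither ideal changes if we put $v'$ in place of $v$,
respectively $v - z_2$. The cokernel is now graded by the powers of
$v'$, and by~\eqref{vdm} its length is
\[ q^a \sum_{0 \le \beta < \gamma_b \nu}
\lceil \gamma_a(\nu - \beta/\gamma_b) \rceil^2
= \tfrac13 w_a^2 \gamma_b \nu^3 + O(\nu^2). \]
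Summing over all $(a,b)$ gives $\ell_2$.
\end{proof}

Consider the defect of the $dm$ natural maps
$C^{dm} \to X_1 \times X_2$. Its zeroth Fitting ideal vanishes to
order at least $\ell_2$ along each diagonal divisor. It also vanishes
along $\ell_1$ times the pullback of $x^*S_1 + y^*S_2$ from each
factor. Here we use that Fitting ideals commute with base change, and
can only grow on passing to a quotient. These divisors have no common
components and $C^{dm}$ is smooth, so the ideal vanishes along their
sum. We pull back to $T$ and use~\eqref{collisions}. The defect of the
maps $\xi^{(i)} = (xP_i, yP_i)$ is then a torsion sheaf on $T$ of
length at least
\begin{equation}
\label{lower}
\frac{(p-1) rme}{12} \, \ell_1
+ \frac{rme}{24} \Big( 1 - \frac{6}{N} \Big) \ell_2 .
\end{equation}

Let ${\mathcal V}$ be the direct image on $T$ of
$\bigoplus_{i,a,b} L^\nu \otimes \OO_{Y_{ab}(\xi^{(i)})}$. Since
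$\gamma_a \le 1$, Lemma~\ref{lem:interp} shows that
$H^0(L^\nu) \otimes \OO_T \to {\mathcal V}$ is generically surjective.
The image is globally generated, and so has non-negative degree.
Therefore $\deg {\mathcal V}$ is at least the length of the cokernel,
which is at least~\eqref{lower}.

On the other hand, the summand indexed by $(i,a,b)$ is filtered with
quotients
\[ (\phi^a x P_i, \phi^b y P_i)^* \big( L^\nu \otimes
(K_{X_1}^\alpha \boxtimes K_{X_2}^\beta) \big),
\qquad \alpha/\gamma_a + \beta/\gamma_b < \nu. \]
The sum of $q^a \alpha$ over this triangle is
$\frac16 w_a^2 \gamma_b \nu^3 + O(\nu^2)$, and symmetrically for
$q^b \beta$. As $2g - 2 \le m/6$, we obtain
\[ \limsup_{\nu \to \infty} \frac{\deg {\mathcal V}}{\nu^3} \le
\frac{rme}{36} \, \gamma \sum_a w_a^2 + O(re\lambda). \]
Comparing with~\eqref{lower} and multiplying by $72/(rme)$ gives
\[ \Big( 1 - \frac{6}{N} \Big) \tau \le 2 \gamma \, Q(w^+) + O\big(\sqrt{d/m}\,\big). \]
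Since $1/N \le (d/m)^{1/3}$, it follows from~\eqref{gap} that
$d \gg m$. This proves Theorem~\ref{thm2}.

\section{Correspondences of small degree}
\label{sec:small}

We begin the proof of Proposition~\ref{prop:deg} by showing that a
correspondence of small degree has many rational points. By
Remark~\ref{rem:sep} we need only consider separable correspondences
$D$. Let $R_1$ and $R_2$ be the differents of $x$ and $y$. If $D$ is
defined over $\F_q$, we write $\Sigma$ for the set of points of
$C(\F_q)$ where $x$ and $y$ are both unramified and both take
supersingular values. We then define an effective divisor
\[ \Delta = R_1 + R_2 + x^*(S_1 + \infty_1) + y^*(S_2 + \infty_2) - 2 \Sigma. \]

\begin{Lemma}
\label{lem:points}
For each $\theta > 0$ there exists $\eta = \eta(p,\theta) > 0$ such
that every separable correspondence $D$ of degree at most $\eta m$ is
defined over $\F_q$ and satisfies $\deg \Delta < \theta |\Sigma|$.
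\end{Lemma}
\begin{proof}
For real divisors $Z$ and $Z'$ on $X_1 \times X_2$, of degrees
$(e_1,e_2)$ and $(e_1',e_2')$ over the two factors, put
\[ \langle Z, Z' \rangle = e_1 e_2' + e_2 e_1' - Z \cdot Z'. \]
This form is positive semidefinite by the Hodge index theorem. The
operators $\Phi_1 = p^{-1}(\phi \times 1)_*$ and
$\Phi_2 = p^{-1}(1 \times \phi)_*$ are invertible isometries, and take
irreducible curves to positive multiples of irreducible curves. Let
$e_1 = \deg x$ and $e_2 = \deg y$. By symmetry we may assume
$e_1 \ge e_2$. We put $\mu = m e_1/6$, so that $s e_1 = (p-1)\mu/2$
and $e_1 e_2 \le 6 \eta \mu$.

Let $\delta$ be the difference between the arithmetic and geometric
genus of $D$. By adjunction and the Hurwitz formula for $y$,
\begin{equation}
\label{self}
\langle D, D \rangle \le 2 e_1 e_2 + \mu - \deg R_2 - 2 \delta.
\end{equation}
The divisor $\Phi_1^a D$ has degrees $(p^a e_1, p^{-a} e_2)$, so for
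$a \ne 0$ it is not supported on $D$. For $a \ge 1$ the divisor
$Z_a = (\phi^a x, y)^* D - x^* S_1$ on $C$ is effective. Indeed the
maps $(\phi^a x, y)$ and $(x,y)$ agree on the subscheme $x^*S_1$.
Moreover
\begin{equation}
\label{cross}
\langle D, \Phi_1^a D \rangle = (p^a + p^{-a}) e_1 e_2
- p^{-a} (s e_1 + \deg Z_a).
\end{equation}

Take $w$ as in Lemma~\ref{lem:Q}, with $n \ge 2$, and put
$V = \sum_{a \in \Z} w_a \Phi_1^a D$. By~\eqref{self}
and~\eqref{cross},
\[ \langle V, V \rangle + \deg R_2 + 2\delta + p^{-1} \deg Z_1
\le \big( Q(w) + O_n(\eta) \big) \mu. \]
Given $\theta' > 0$, we choose first $n$ and then $\eta$ so that the
right hand side is at most $\theta' \mu$. We may also assume
$1/N \le \theta'$, since $\eta m \ge 2$. Each term on the left is
non-negative. As $\deg R_2 = \deg R_1 + (2g-2)(e_1 - e_2)$, we also
have $\deg R_1 \le \theta' \mu$ and $s(e_1 - e_2) \ll \theta' \mu$.

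By comparing degrees, $\Phi_1^a D$ and $\Phi_2 D$ can have the same
support only if $a = -1$, and then $(\phi \times \phi)(D) = D$. Suppose
this does not happen. Then all the intersection numbers
$\Phi_1^a D \cdot \Phi_2 D$ are non-negative, and the one with $a=0$
is at least $s e_2/p$. Hence
\[ \langle V, \Phi_2 D \rangle \le - s e_2/p + O_n(\eta) \mu. \]
But Cauchy--Schwarz gives
$|\langle V, \Phi_2 D \rangle| \ll \sqrt{\theta'}\, \mu$. For small
$\theta'$ and $\eta$ this is a contradiction. So $D$ is stable under
$\phi \times \phi$, which means that it is defined over $\F_q$.

There are at least $s e_2 - 2 \deg R_2$ points $P \in C$ where $y$ is
unramified and $y(P) \in S_2$. For each of them
$(\phi x(P), y(P)) = (\phi x(P), \phi y(P))$ lies on $D$. So either
$x(P) \in S_1$ or $P$ lies in $Z_1$. We discard the points in $Z_1$,
those in $R_1$, and the at most $2\delta$ points above singularities
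of $D$. Each remaining point is the only point of $C$ above a rational
point of $D$, and so belongs to $\Sigma$. Thus
$|\Sigma| \ge s e_1 - O(\theta' \mu)$ and
$\deg \Delta \ll \theta' \mu$. The lemma follows on taking $\theta'$
small.
\end{proof}

\section{Constructing the isogeny}
\label{sec:isog}

Proposition~\ref{prop:deg} follows from Lemma~\ref{lem:points} and the
next result.

\begin{Proposition}
\label{prop:isog}
There is a constant $\theta = \theta(p) > 0$ such that every separable
correspondence over $\F_q$ with $\deg \Delta < \theta |\Sigma|$ is
special.
\end{Proposition}

Let $E_1$ and $E_2$ be the two elliptic curves over $K = \F_q(C)$. We
identify their crystals one $p$-adic digit at a time. The obstruction
at each step will be an element of $K$ with polar divisor at most
$c\Delta$, where $c$ depends only on $p$ and not on the step. We
choose $\theta = 1/(c(q+1))$. By Lemma~\ref{lem:gon} every such
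function is then constant.

We use the following description of crystalline cohomology; see
\cite{Katz}. Let $\OO$ be a Cohen ring of $K$ and $\sigma$ a lift to
$\OO$ of the $p$-power map. An elliptic curve over $K$ gives a free
$\OO$-module $H$ of rank $2$, with a symplectic form, a connection
$\nabla$, a horizontal $\sigma$-linear map $F$, and a Hodge line
$\omega \subset H/pH$. We call a basis $e_1,e_2$ {\em adapted} if it
is symplectic and $e_1$ lifts a generator of $\omega$. In such a basis
$\nabla = d + A$ and $F = M \operatorname{diag}(p,1)\, \sigma$, where
$A$ has trace zero and $M \in \SL_2(\OO)$. Horizontality means that
\begin{equation}
\label{horiz}
dM + AM = M A^\sharp, \qquad \text{where} \quad
\mat{a}{b}{c}{d}^{\!\sharp} =
\mat{\sigma a}{p\,\sigma b}{p^{-1}\sigma c}{\sigma d}.
\end{equation}
Note that $\sigma$ of any differential is divisible by $p$. We put
$h = M_{22}$ and $\kappa = A_{21}$. Modulo $p$ these are the Hasse
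invariant and the Kodaira--Spencer map, and for our curves both are
non-zero. We call an adapted basis {\em split} if $e_2$ spans the
image of $F$ modulo $p$. For a split basis~\eqref{horiz} gives,
modulo $p$,
\begin{equation}
\label{split}
M \equiv \mat{h^{-1}}{0}{h\psi}{h}, \quad
A \equiv \mat{dh/h}{0}{\kappa}{-dh/h}, \quad
d\psi + h^{-2}\kappa \equiv p^{-1} \sigma \kappa
\end{equation}
for some $\psi$. In particular the Cartier operator takes
$h^{-2}\kappa$ to $\kappa$, and so $h^{-2}\kappa$ is not exact modulo
$p$. We add subscripts $1$ and $2$ to distinguish the two curves.

Let $u : H_1 \to H_2$ be an isomorphism that respects the Hodge lines
and has determinant in $\Z_p^\times$. We say that $u$ has {\em level}
$n \ge 1$ if
\[ u^{-1} \nabla_2 u = \nabla_1 + p^n \alpha, \qquad
u^{-1} F_2 u = (1 + p^n \Theta) F_1 \]
with $\alpha$ and $\Theta$ integral. In matrices this reads
\begin{equation}
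\label{level}
du + A_2 u - u A_1 = p^n u \alpha, \qquad
M_2 u^\sharp - u M_1 = p^n u \Theta M_1.
\end{equation}
Both $\alpha$ and $\Theta$ have trace zero modulo $p$. We define
$f \in K$ by requiring that $\Theta F_1 \equiv f F_1$ modulo $p$ and
the Hodge line. Thus, in any adapted bases,
\begin{equation}
\label{deff}
f \, u_{22} \, h_1 \equiv p^{-n} (M_2 u^\sharp - u M_1)_{22} \pmod{p}.
\end{equation}

Neither the level nor $f$ depends on $\sigma$. Indeed if $\sigma'$ is
another lift, and $z$ lifts a separating variable, then $F$ is
replaced by
\[ F' = \sum_{j \ge 0} \frac{(\sigma' z - \sigma z)^j}{j!} \, F \, \nabla_{d/dz}^j. \]
The coefficients with $j \ge 1$ are divisible by $p$, so
$u^{-1} F_2' u \equiv (1 + p^n \Theta) F_1'$ modulo $p^{n+1}$. This
suffices, since a $\sigma'$-linear map divisible by $p$ factors
through $F_1'$.

\begin{Lemma}
\label{lem:start}
After twisting $E_2$ by a quadratic character unramified outside
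$\Delta$, there is an isomorphism of level $1$.
\end{Lemma}
\begin{proof}
We work modulo $p$ in split bases. The form
$h_1 \kappa_1^{(p-1)/2}$ does not depend on the basis, and has divisor
$x^*S_1 + \frac{p-1}{2}(R_1 - x^* \infty_1)$. Likewise for $E_2$. So
if $\xi = \kappa_2/\kappa_1$, then $\rho = \xi^{(p-1)/2} h_2/h_1$ has
polar divisor at most $p\Delta$, and is constant. Applying the Cartier
operator to $h_2^{-2} \kappa_2 = \rho^{-2} \xi^p h_1^{-2} \kappa_1$
shows that $\rho = \pm 1$. Choose $a \in \Z_p^\times$ with
$a^{(p-1)/2} \equiv \rho$.

The function $\xi$ has even order outside $\Delta$. Twisting $E_2$ by
$K(\sqrt{a\xi})$ divides $\kappa_2$ by $a\xi$ and multiplies $h_2$ by
$(a\xi)^{(p-1)/2}$. We then have $a \kappa_2 = \kappa_1$ and
$h_2 = h_1$. By~\eqref{split}, $u = \operatorname{diag}(a,1)$ is
horizontal modulo $p$, and $d(a\psi_2 - \psi_1) = 0$. So
$a\psi_2 - \psi_1 \equiv b^p$ for some $b \in \OO$. Multiplying $u$ on
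the right by
$\left(\begin{smallmatrix} 1 & 0 \\ -pb & 1 \end{smallmatrix}\right)$
gives an isomorphism of level $1$.
\end{proof}

We replace $E_2$ by this twist. We call an isomorphism of level $n$
{\em normalised} if $\alpha$ is strictly upper triangular modulo $p$.
This condition does not depend on the adapted basis, and can always be
arranged. To see this, multiply $u$ on the right by $\exp(p^n J)$
where
$J = \left(\begin{smallmatrix} b_0 & b_1 \\ 0 & -b_0 \end{smallmatrix}\right)$.
The result still has level $n$, and $\alpha$ changes by $dJ + [A_1,J]$
modulo $p$. This adds $2 b_0 \kappa_1$ to $\alpha_{21}$ and
$db_0 - b_1 \kappa_1$ to $\alpha_{11}$, so we may solve for $b_0$ and
$b_1$.

\begin{Lemma}
\label{lem:poles}
If $u$ is normalised of level $n$, then $f$ has polar divisor at most
$c\Delta$, where $c$ depends only on $p$.
\end{Lemma}
\begin{proof}
Let $P$ be a closed point of $C$, and $W$ the Witt ring of its residue
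field. Let $z \in \OO$ lift a uniformiser at $P$, take
$\sigma z = z^p$, and embed $\OO$ in the $p$-adic completion of
$W((z))$. If $P$ is not in $\Delta$ then both curves have good
reduction. If $P$ is in $\Delta$, we enlarge the residue field and
replace $z$ by $\sqrt{z}$, so that both have good or split
multiplicative reduction. In either case there are adapted bases in
which $M_i \in \SL_2(W[[z]])$ and $A_i$ has entries in
$W[[z]]\,dz/z$. For good reduction the entries lie in $W[[z]]\,dz$.
For a Tate curve, with parameter lifted to
${\mathfrak q} \in z^j W[[z]]^\times$, we may take
\[ A = \mat{0}{0}{d{\mathfrak q}/{\mathfrak q}}{0}, \qquad
M = \mat{1}{0}{p^{-1}\log(\sigma{\mathfrak q}/{\mathfrak q}^p)}{1}. \]
We write differentials as multiples of $dz/z$. Differentiation then
does not increase the order of a pole. Let $\ell$ be the order of
vanishing of $\kappa_1$ modulo $p$. Then $\ell = 1$ if $P$ is not in
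$\Delta$, and $\ell \le 2(1 + \ord_P R_1)$ in general.

We first bound the order $\pi \ge 0$ of the pole of $u$ modulo $p^n$.
By~\eqref{level}, $u^\sharp$ has a pole of order at most $\pi$ modulo
$p^n$. But $\sigma$ multiplies orders of poles by $p$. So
\begin{equation}
\label{entries}
u_{11} \bmod{p^n}, \quad u_{22} \bmod{p^n}, \quad
u_{21} \bmod{p^{n+1}}, \quad u_{12} \bmod{p^{n-1}}
\end{equation}
all have poles of order at most $\pi/p$. By the $(1,1)$ entry of the
first equation in~\eqref{level}, the same is true of
$\kappa_1 u_{12}$ modulo $p^n$. Write $u_{12} = b + p^{n-1} b'$, where
$b$ has a pole of order at most $\pi/p$. Then $b'$ modulo $p$ has a
pole of order at most $\pi/p + \ell$. Therefore
\begin{equation}
\label{polebound}
\pi \le \pi/p + \ell.
\end{equation}

Next write $u = u^\circ + p^n U$, where $u^\circ$ has entries in
$z^{-\pi} W[[z]]$ and $U_{21} \equiv 0$ modulo $p$. Since $u$ is
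normalised, the $(1,1)$ and $(2,1)$ entries of $du + A_2 u - u A_1$
vanish modulo $p^{n+1}$. The $(2,1)$ entry, and the fact that $\det u$
is constant, show that
\begin{equation}
\label{system}
\kappa_2 U_{11} - \kappa_1 U_{22} \qquad \text{and} \qquad
u_{22} U_{11} + u_{11} U_{22}
\end{equation}
have poles of order at most $2\pi$ modulo $p$. Modulo $p$ we also have
$\kappa_2 u_{11} \equiv \kappa_1 u_{22}$, and $u_{11} u_{22}$ is a
non-zero constant. So the linear forms~\eqref{system} have determinant
$2 \kappa_1 u_{22}$, which vanishes to order at most $\ell + \pi$.
This bounds the poles of $U_{11}$ and $U_{22}$ modulo $p$. The $(1,1)$
entry then bounds the pole of $\kappa_1 U_{12}$.

\medskip

\noindent
{\bf Case $P$ in $\Delta$.}
By~\eqref{polebound} and the last paragraph, $u$ modulo $p^{n+1}$ has
a pole of order $O(\ell)$. The right hand side of~\eqref{deff} depends
only on $u$ modulo $p^{n+1}$. So $f$ has a pole of order
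$O(\ell + \ord_P x^*S_1)$, which is $O(\ord_P \Delta)$.

\medskip

\noindent
{\bf Case $P$ not in $\Delta$.}
Here~\eqref{polebound} gives $\pi < p$, so the
entries~\eqref{entries} are regular. We repeat the argument with $dz$
in place of $dz/z$. Now $\kappa_1$ is a unit, and we find that $\pi=0$
and that $u$ is regular modulo $p^{n+1}$. If $P \notin \Sigma$ then
$h_1$ is a unit, and $f$ is regular by~\eqref{deff}.

If $P \in \Sigma$ then $h_1$ has a simple zero modulo $p$, and we must
show that the right hand side of~\eqref{deff} vanishes at $P$. Replace
$u$ by a matrix over $W[[z]]$ congruent to it modulo $p^{n+1}$, and
put $z = 0$. We still have $F_2 u - u F_1 = p^n \Theta' F_1$ with
$\Theta'$ integral. Hence
\[ F_2^2 u - u F_1^2 = p^n (F_2 \Theta' F_1 + \Theta' F_1^2). \]
Since $P$ is rational over $\F_q$, the maps $F_i^2$ are given by the
Frobenius endomorphisms of the fibres, and so are the scalars $\pm p$.
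The left hand side is therefore $0$ or $\pm 2pu$. The second is
impossible, because $F_2 \Theta' F_1$ has rank at most $1$ modulo $p$.
So $F_2 \Theta' F_1 \equiv 0$ modulo $p$. The kernel of $F_2$ modulo
$p$ is the Hodge line, and so the second coordinate of
$\Theta' F_1 e_2$ vanishes modulo $p$. This is what we had to show.
\end{proof}

\begin{Lemma}
\label{lem:lift}
If there is an isomorphism of level $n$, then there is one of level
$n+1$.
\end{Lemma}
\begin{proof}
Take $u$ normalised. By Lemma~\ref{lem:poles}, $f$ is constant. The
pairs $(A_1,M_1)$ and $(A_1 + p^n \alpha, (1 + p^n \Theta) M_1)$ both
satisfy~\eqref{horiz}. Since $p$ divides $\alpha_{21}$, it divides
$\alpha^\sharp$. Subtracting, we obtain
\[ d\Theta + [A_1, \Theta] \equiv -\alpha \pmod{p}. \]
In a split basis we have $\Theta_{22} \equiv -\Theta_{11} \equiv f$.
By~\eqref{split} the last congruence becomes
\[ df + \Theta_{12} \kappa_1 \equiv 0, \qquad
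d(h_1^2 \Theta_{12}) \equiv -h_1^2 \alpha_{12}, \qquad
d(h_1^{-2} \Theta_{21}) \equiv 2 f h_1^{-2} \kappa_1. \]
The first two give $\Theta_{12} \equiv 0$ and $\alpha \equiv 0$. As
$h_1^{-2}\kappa_1$ is not exact, the third gives $f = 0$, and then
$\Theta_{21} \equiv h_1^2 b^p$ for some $b \in \OO$. Multiplying $u$
on the right by
$\left(\begin{smallmatrix} 1 & 0 \\ -p^{n+1}b & 1 \end{smallmatrix}\right)$
subtracts $h_1^2 b^p$ from $\Theta_{21}$, and has no other effect on
$\Theta$ or $\alpha$ modulo $p$. The result has level $n+1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:isog}]
By Lemmas~\ref{lem:start} and~\ref{lem:lift} there are isomorphisms of
every level $n$. We saw in the proof of Lemma~\ref{lem:poles} that
they are regular modulo $p^n$ at each closed point outside $\Delta$.
At such a point the traces of Frobenius of $E_1$ and $E_2$ are
therefore congruent modulo every power of $p$, and so are equal. By
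the Chebotarev density theorem, and Zarhin's proof \cite{Zarhin} of
semisimplicity and the Tate conjecture for abelian varieties over
global fields of odd characteristic, $E_1$ and $E_2$ are isogenous.
We changed $E_2$ only by a twist, so $D$ is special.
\end{proof}

\end{document}
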